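\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Om}{\Omega}
\newcommand{\tO}{\widetilde\Omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
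\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Single-logarithmic stability for Maxwell's equations\\ with local data and no known boundary layer}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that electromagnetic measurements at one frequency, made on an arbitrary open portion of the boundary of a Lipschitz body, determine the permittivity, the permeability and the conductivity on every compact subset of the body with a single-logarithmic rate of stability. The coefficients are not assumed to be known anywhere, and the medium may be bi-isotropic. A logarithmic rate is the best possible. The main tool is a maximum principle in the complex frequencies of exponential solutions. It allows us to carry an exponentially accurate relation between the fields of two media across a region where the media are only logarithmically close.
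\end{abstract}

\section{Introduction}

The subject of this paper is the stability of the inverse boundary problem for the time-harmonic Maxwell equations, when the fields are applied and measured on the same, arbitrarily small, portion $\Sigma$ of the boundary. With data on the whole boundary, uniqueness is due to Ola, P\"aiv\"arinta and Somersalo \cite{OPS}, see also \cite{OS} and, for chiral media, \cite{McD}. Logarithmic stability is due to Caro \cite{C1}. With partial data, the published results known to us need an additional hypothesis. In \cite{COS,C2} the inaccessible part of the boundary is flat or spherical, in \cite{COST} the measured set is constrained by a Carleman weight, and the uniqueness theorem of \cite{BMR} requires the coefficients to be known near the whole boundary.

For the conductivity equation, Alessandrini and Kim \cite{AK} obtained a single-logarithmic estimate from an arbitrary $\Sigma$, again for coefficients known near the boundary, and they proposed their method as a model for other problems with local data. Without a known layer, the estimates of \cite{HW,CDR} contain two logarithms and require specially placed measurements. Uniqueness from an arbitrary $\Sigma$ has recently been announced for smooth conductivities, metrics and connections \cite{O1,O2}, see also \cite{UW}.

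Here we prove, in Theorem \ref{main}, that for Maxwell's equations neither a known layer nor a geometric condition is needed. If the local boundary maps of two media differ by $\ve$, then on each compact subset $D$ of the body the media differ by at most $C|\log\ve|^{-\delta}$. The theorem covers the four coefficients of a general bi-isotropic medium. Proposition \ref{opt} shows that the form of this modulus cannot be improved. The exponent $\delta$ depends on $D$, and we make no claim on the rate up to the inaccessible boundary.

In \cite{AK} the data are moved through the known layer with a H\"older loss. When the layer is unknown, one can hope to show only that the two media are logarithmically close in it, and treating this discrepancy as a new data error would add a logarithm at each step. We therefore propagate a different piece of information. If $U$ and $U+Z$ are fields in the two media with the same boundary datum, then $Z=TU$ up to an error $e^{-1/r^2}$, where $T$ is an operator of norm at most $r$ which enlarges supports by at most $r$. Theorem \ref{local} extends such a relation across a sphere, at the sole cost of replacing $r$ by a power of $r$. Since initially $r$ is of order $|\log\ve|^{-1/2}$, one logarithm remains after any finite number of steps.

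Several ideas come from earlier work. Operators transferring local solutions of one equation to another are used, in an exact form, in \cite{O1}, together with the advance of a frontier by touching balls. Inversion in a sphere, followed by a maximum principle for a Fourier--Laplace transform, is the scheme of \cite{DKSU} for the linearized scalar problem. The reduction to a Dirac system is a variant of the one in \cite{OS}, the $\bar\p$-equation for exponential solutions goes back to \cite{BC,NH}, and the duality argument of Lemma \ref{push} is that of \cite{RS}. The principal new step is Proposition \ref{key}, a maximum principle for pairs of exponential solutions which absorbs their failure to be holomorphic in the frequency.

Section \ref{prel} contains the assumptions and the statement of Theorem \ref{main}. In Section \ref{proofmain} we set up the geometry, state Theorem \ref{local} and deduce Theorem \ref{main} from it. Theorem \ref{local} is proved in Section \ref{core}.

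\section{Notation and main assumptions}\label{prel}

We denote by $B_r(x)$ the open ball in $\R^3$ with centre $x$ and radius $r$, and set $B_r=B_r(0)$. A \emph{field} is a pair $U=(U^1,U^2)$ of $\C^3$-valued functions. Matrices of order two act on the upper index. The dot product and the pairing $\la U,V\ra=\int(U^1\cdot V^1+U^2\cdot V^2)$ are bilinear, and the superscript $t$ denotes transposition. We write $\|U\|_X$ for the norm of $L^2(X)$, omitting $X$ when it is the whole domain of $U$, and $\|U\|_{\curl}=\|U\|+\|\curl U\|$.

Let $\Om\subset\R^3$ be a bounded connected open set with Lipschitz boundary and outer normal $\nu$. Let $\Sigma$ be a nonempty open subset of $\p\Om$, and fix $\omega>0$. A medium is a complex matrix function $M=\left(\begin{smallmatrix}\gamma&\alpha\\ \beta&\mu\end{smallmatrix}\right)$, and Maxwell's equations read
\[
\curl E=i\omega(\beta E+\mu H),\qquad \curl H=-i\omega(\gamma E+\alpha H).
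\]
In the isotropic case $\alpha=\beta=0$, $\mu$ is the permeability, $\re\gamma$ is the permittivity and $\omega\im\gamma$ is the conductivity. With $U=(E,H)$ the system becomes
\[
PU:=\curl U-AU=0,\qquad A=i\omega\begin{pmatrix}\beta&\mu\\-\gamma&-\alpha\end{pmatrix}.
\]
The transposed operator is $P^tV=\curl V-A^tV$.

\begin{defn}\label{adm}
A medium is \emph{admissible with constant $\Theta$} if
\[
\|M\|_{W^{4,\infty}(\Om)}+\|M^{-1}\|_{L^\infty(\Om)}\le\Theta
\]
and if, for every field $s\in L^2(\Om)$, the problem $PU=s$ in $\Om$, $\nu\times U^1=0$ on $\p\Om$, has a unique solution $U=Gs$ in $H(\curl;\Om)$, with $\|Gs\|_{\curl}\le\Theta\|s\|$.
\end{defn}

The second condition is the quantitative form of the usual requirement that $\omega$ is not a resonance. By duality, $V=G^ts$ solves $P^tV=s$, $\nu\times V^2=0$, and $\|V\|_{\curl}\le C\|s\|$.

\begin{defn}
Let $X(\Sigma)$ be the space of traces $\nu\times F$ of vector functions $F\in H(\curl;\Om)$ vanishing near $\p\Om\setminus\Sigma$. The norm of a trace is the infimum of the $H(\curl;\Om)$ norms of all its extensions. The \emph{local admittance map} $\Lambda^\Sigma_M:X(\Sigma)\to X(\Sigma)^*$ is defined by
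\[
\la\Lambda_M^\Sigma f,\nu\times F\ra=\int_\Om(\curl H\cdot F-H\cdot\curl F),
\]
where $U=(E,H)$ solves $PU=0$ in $\Om$, $\nu\times E=f$.
\end{defn}

Thus $\Lambda^\Sigma_Mf$ is the tangential magnetic field on $\Sigma$.

\begin{thm}\label{main}
Let $D$ be a compact subset of $\Om$. There exist $C>0$ and $\delta\in(0,1)$, depending only on $\Om,\Sigma,D,\omega,\Theta$, with the following property. If $M_1,M_2$ are admissible with constant $\Theta$ and $\|\Lambda^\Sigma_{M_1}-\Lambda^\Sigma_{M_2}\|\le\ve$, with $0<\ve<e^{-1}$, then
\[
\|M_1-M_2\|_{L^\infty(D)}\le C|\log\ve|^{-\delta}.
\]
In particular, $\Lambda^\Sigma_{M_1}=\Lambda^\Sigma_{M_2}$ implies $M_1=M_2$ in all of $\Om$.
\end{thm}

The next statement is an adaptation of Mandache's argument \cite{M}.

\begin{prop}\label{opt}
Suppose that $M=I$ is admissible with constant $\Theta/2$ and that $D$ contains a ball. For arbitrarily small $\ve>0$ there are isotropic media $M_1,M_2$, admissible with constant $\Theta$ and equal to $I$ outside $D$, such that
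\[
\|\Lambda^{\p\Om}_{M_1}-\Lambda^{\p\Om}_{M_2}\|\le\ve,\qquad \|M_1-M_2\|_{L^\infty(D)}\ge|\log\ve|^{-10}.
\]
\end{prop}

\section{Proof of Theorem \ref{main}}\label{proofmain}

The index $j=1,2$ marks the objects associated with $M_j$, and $Q=A_2-A_1$. Constants in this section depend only on $\Om,\Sigma,\omega,\Theta$ and on the sets under consideration.

If $P_1U=0$ in $\Om$ and $\nu\times U^1\in X(\Sigma)$, we put $Z_U=G_2(QU)$. Then $U+Z_U$ is the solution of the second system with the same boundary datum, and Green's formula gives
\begin{equation}\label{data}
|\la QU,V\ra_\Om-\la Z_U,P_2^tV\ra_\Om|\le C\ve\|U\|_\Om\|V\|_{\curl}\qquad\text{whenever }\nu\times V^2\in X(\Sigma).
\end{equation}

We extend $M_1,M_2$ to $\R^3$ with bounded $W^{4,\infty}$ norms. The two extensions need not agree. We fix small coordinate cylinders $\cC'\Subset\cC$, centred at a point of $\Sigma$, in which $\Om$ lies on one side of a Lipschitz graph. We require that $\overline\cC\cap\p\Om\subset\Sigma$, that $\cA=\cC\setminus\overline\Om$ is connected, and that $M_j^{-1}$ is bounded in $\cC$. Finally we set $\tO=\Om\cup\cC'$ and choose a ball $B_*\Subset\cA$ at positive distance from $\tO$.

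Sources can be moved at an exponential cost, according to the following lemma. Its proof is given in Section \ref{core}.

\begin{lem}\label{push}
Let $\cN$ be a bounded connected open set on which $A$ is bounded in $W^{4,\infty}$ and $A^{-1}$ is bounded. Let $K\subset\cN$ be compact and let $B\Subset\cN$ be a ball. For every $\tau\ge0$, each field $s\in L^2$ supported in $K$ can be written as $s=PY+f+d$, where $Y,d$ are supported in a fixed compact subset of $\cN$, $f$ is supported in $\overline B$, and
\[
\|d\|\le e^{-\tau}\|s\|,\qquad \|Y\|_{\curl}+\|f\|\le Ce^{C\tau}\|s\|.
\]
The constant $C$ depends only on the sets and on the bounds for $A$ and $A^{-1}$.
\end{lem}

\begin{lem}\label{ext}
For each $s\in L^2(\tO)$ there is a field $\widetilde Gs$ such that $P_1\widetilde Gs=s$ in $\tO$, $\nu\times(\widetilde Gs)^1\in X(\Sigma)$ and $\|\widetilde Gs\|_{\curl}\le C\|s\|$.
\end{lem}

\begin{proof}
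Take $\eta\in C_c^\infty(\cC)$ equal to $1$ near $\overline{\cC'}$, and let $U=G_1(s|_\Om)$. The field $(1-\eta)U$, set equal to zero in $\cC'$, satisfies $P_1((1-\eta)U)=s-s'$ in $\tO$, where $s'=\eta s+1_\Om\nabla\eta\times U$. Apply Lemma \ref{push} to $s'$, with $\cN=\cC$, $B=B_*$, and with $\tau$ fixed so that $\|d\|\le\|s\|/2$. We obtain $P_1((1-\eta)U+Y)=s-d$ in $\tO$. Now repeat the construction with $d$ in place of $s$ and sum the resulting geometric series.
\end{proof}

Our main tool is stated in a normalized position. A matrix function $A$ on $B_{12}$ is called \emph{$(\Theta_0,\kappa)$-flat} if, for some constant matrix $A_0$,
\[
\|A-\kappa A_0\|_{W^{4,\infty}(B_{12})}\le\Theta_0\kappa^2,\qquad |A_0|+|A_0^{-1}|\le\Theta_0 .
\]
An operator $T$ on $L^2$ has \emph{width} at most $r$ if $TU$ always vanishes at distance greater than $r$ from the support of $U$. Given $b\in(0,1)$ and $r\geq0$, we set
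\[
K_r=\{x_3\le r-b|x|^2\},\qquad \cS=\{1<|x|<2\},
\]
\[
|U|_0=\|U\|_{B_2\cap\{x_3\le r\}},\qquad |U|_b=\|U\|_{B_2\cap\{x_3\le-b/2\}}.
\]
For a distribution $d$, we let $\|d\|_*$ be the supremum of $|\la d,V\ra|$ over $V\in C_c^\infty(B_3)$ with $\|V\|_{\curl}\le1$.

\begin{thm}\label{local}
Given $\Theta_0\geq1$, there is $\kappa_0>0$ as follows. For $0<\kappa\le\kappa_0$ and $b\in(0,1)$ there exist $\rho\in(0,1/10)$ and $c_*\in(0,1)$, and for each $\Theta_1$ there exists $r_0>0$, such that the following holds for $0<r\le r_0$. Let $A_1,A_2$ be $(\Theta_0,\kappa)$-flat, and let $S=q+T$ be an operator on $L^2(B_{12})$ satisfying these two conditions.
\begin{enumerate}
\item[(i)] $q$ is a matrix function supported in $K_0$ with $\|q\|_{L^\infty}+\|q\|_{BV}\le\Theta_1$. The operator $T$ has norm and width at most $r$, and $T=1_{K_r}T1_{K_r}$.
\item[(ii)] If $U,V\in H(\curl)$ have compact support in $B_2$, and $P_1U$, $P_2^tV$ are supported in $\overline\cS$, then
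\[
|\la SU,V\ra|\le\Theta_1\big(|U|_0|P_2^tV|_b+|P_1U|_b|V|_0+|P_1U|_b|P_2^tV|_b\big)+e^{-1/r^2}\|U\|_{\curl}\|V\|_{\curl}.
\]
\end{enumerate}
Put $r'=r^{c_*}$. Then:
\begin{enumerate}
\item[(a)] $\|q\|_{B_\rho}\le r'$.
\item[(b)] There is an operator $T'$, of norm and width at most $r'$, such that
\[
\|Z-T'U\|_{B_\rho}\le e^{-1/r'^2}\big(\|U\|+\|Z\|+e^{1/r^2}\|d\|_*\big)
\]
whenever $U,Z\in L^2(B_{12})$, $P_1U=0$ in $B_{12}$, $Z$ is supported in $K_r$, and $P_2Z=SU+d$ in $B_3$.
\end{enumerate}
\end{thm}

It is important that $\rho$ does not depend on $\Theta_1$. We shall apply the theorem repeatedly, to enlarge sets of the following kind. Let $\mathcal U$ be the space of $L^2$ solutions of $P_1U=0$ in $\tO$ with $\nu\times U^1\in X(\Sigma)$.

\begin{defn}
A connected open set $\cW$, with $\cA\subset\cW\subset\Om\cup\cC$, is \emph{reached} if there are $c,\ve_0>0$, depending only on $\Om,\Sigma,\omega,\Theta$ and $\cW$, with the following property. For all $M_1,M_2$ as in Theorem \ref{main} with $\ve\le\ve_0$, and for $r=|\log\ve|^{-c}$, there is an operator $T$ on $L^2(\tO)$, of norm and width at most $r$, such that
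\begin{equation}\label{reached}
\|Q\|_{L^\infty(\cW\cap\Om)}\le r,\qquad \|Z_U-TU\|_{\cW\cap\Om}\le e^{-1/r^2}\|U\|_{\tO}\quad\text{for all }U\in\mathcal U .
\end{equation}
\end{defn}

The set $\cA$ is trivially reached.

\begin{prop}\label{step}
For every $R>0$ there is $\rho'>0$, independent of $\cW$, with the following property. Let $\cW$ be reached, let $B_R(x_0)\subset\cW$ and $p\in\p B_R(x_0)$. Assume that either
\[
\text{\rm(I)}\quad \cW=\cA\ \text{ and }\ B_{2R}(x_0)\subset\cC',\qquad\text{or}\qquad\text{\rm(II)}\quad B_{2R}(x_0)\subset\Om .
\]
Then $\cW\cup B_{\rho'}(p)$ is reached.
\end{prop}

\begin{proof}
Let $\iota$ be the inversion in $\p B_R(x_0)$, and let $O$ be an orthogonal matrix with $\det O=-1$ and $Oe_3=(p-x_0)/R$. The map $\Psi(x)=\iota(p+\kappa Ox)$ is conformal and preserves orientation, and $\Psi(B_{12})\Subset B_{2R}(x_0)$ for small $\kappa$. With $b=\kappa/(2R)$, we have $\Psi(x)\notin B_R(x_0)$ exactly when $x\in K_0$.

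We pull back fields as $1$-forms and sources as $2$-forms. This preserves their pairing and replaces $A_j$ by $|D\Psi|\,A_j\circ\Psi$, where $|D\Psi|$ is the conformal factor. The new coefficients are $(\Theta_0,\kappa)$-flat, with $\Theta_0$ independent of small $\kappa$. We fix $\kappa\le\kappa_0$. Then $\rho$ is fixed, independently of $\cW$. From now on we identify $B_{12}$ with its image, which changes norms and distances by bounded factors.

Let $U,V$ be as in (ii), extended by zero. For any $U_0,V_0$ we have
\begin{equation}\label{split}
\la SU,V\ra=\la S(U-U_0),V\ra+\la SU_0,V-V_0\ra+\la SU_0,V_0\ra .
\end{equation}
In both cases $S$ will be defined on all of $L^2(\tO)$, and we shall choose $U_0,V_0$ with $\|U-U_0\|\le C|P_1U|_b$ and $\|V-V_0\|\le C|P_2^tV|_b$. By the support properties of $S$, the first two terms in \eqref{split} are then bounded as required in (ii). It will remain to estimate the third.

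\emph{Case} (I). Let $S=q=1_\Om Q$, which satisfies (i), and define $r$ by $\ve=e^{-2/r^2}$. In $\Om$ put $U_0=U-G_1P_1U$ and $V_0=V-G_2^tP_2^tV$. These choices are allowed, because $x_3\le-b$ on $\overline\cS\cap\Om\subset\overline\cS\cap K_0$. By \eqref{data},
\[
|\la SU_0,V_0\ra|\le C\ve\|U\|_{\curl}\|V\|_{\curl},
\]
which proves (ii). For $U\in\mathcal U$, \eqref{data} also shows that $Z=1_\Om Z_U$ satisfies $P_2Z=SU+d$, with $\|d\|_*\le C\ve\|U\|_{\tO}$.

\emph{Case} (II). Let $r,T$ be as in \eqref{reached}. Put
\[
\mathcal F=\overline\Om\setminus\cW,\qquad \psi=\big(1-r^{-1/2}\dist(\cdot,\mathcal F)\big)_+,\qquad SU=1_\Om(\psi QU+\nabla\psi\times TU).
\]
For $U\in\mathcal U$ we have in $\Om$
\begin{equation}\label{psiZ}
P_2(\psi Z_U)=SU+d,\qquad \|d\|\le r^{-1/2}e^{-1/r^2}\|U\|_{\tO}.
\end{equation}
In $B_{12}$ take $q=1_{K_0}Q$. The function $(\psi-1_{K_0})Q$ vanishes on $\mathcal F$ and is $O(r)$ elsewhere. Hence, for small $r$, the restriction of $S$ to $B_{12}$ satisfies (i) with $r^{1/3}$ in place of $r$.

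Let $\chi_b$ be the indicator function of $B_2\cap\{x_3\le-b/2\}$, and put
\[
U_0=U-\widetilde G(\chi_bP_1U),\qquad V_0=V-G_2^t(\chi_bP_2^tV).
\]
The sources $P_1U_0$ and $P_2^tV_0$ are supported in $K=\overline\cS\cap\{x_3\ge-b/2\}$, which is a compact subset of $\cW$. Lemma \ref{push}, with $\cN=\cW$ and $B=B_*$, gives $P_1U_0=P_1Y+f+d'$. The field $U_1=U_0-Y-\widetilde Gd'$ belongs to $\mathcal U$. For small $r$ we have $SY=0$, since $Y$ is supported at a fixed distance from $\mathcal F$. Therefore
\[
\|S(U_1-U_0)\|\le Ce^{-\tau}\|U\|_{\curl},\qquad \|U_1\|_{\tO}\le Ce^{C\tau}\|U\|_{\curl}.
\]
Both $\psi Z_{U_1}$ and $V_0$ satisfy the homogeneous boundary conditions, and $\psi=0$ on $K$. Thus
\[
\la P_2(\psi Z_{U_1}),V_0\ra=\la\psi Z_{U_1},P_2^tV_0\ra=0.
\]
Choosing $\tau=1/(2Cr^2)$ and using \eqref{psiZ}, we find $|\la SU_0,V_0\ra|\le Ce^{-c/r^2}\|U\|_{\curl}\|V\|_{\curl}$. So (ii) also holds with $r^{1/3}$ in place of $r$. For $U\in\mathcal U$ we take $Z=\psi Z_U$.

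\emph{Conclusion.} In both cases Theorem \ref{local} applies, and $r'$ is bounded by a negative power of $|\log\ve|$. On $(\Psi(B_\rho)\cap\Om)\setminus\cW$ we have $q=Q$ and $Z=Z_U$. Choose $\rho'$ with $B_{2\rho'}(p)\subset\Psi(B_\rho)$. By (a) and \eqref{reached}, $\|Q\|_{B_{2\rho'}(p)\cap\Om}\le Cr'$. Since $Q$ is Lipschitz and $\Om$ has the cone property, $|Q|\le Cr'^{2/5}$ in $B_{\rho'}(p)\cap\Om$. By (b), the operator $1_\cW T+1_{B_{\rho'}(p)\setminus\cW}T'$, with $T=0$ in Case (I), satisfies \eqref{reached} on the enlarged set, with a smaller exponent $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $x_0\in\cA$ close to the centre of $\cC'$, and let $p$ be a nearest point of $\overline\Om$. Case (I) of Proposition \ref{step} gives a reached set containing a neighbourhood of $p$, hence a neighbourhood of some $x_*\in\Om$. Choose $R$ so small that $B_R(x_*)$ lies in this set, and that every point of $D$ can be joined to $x_*$ by a path in $\Om$ at distance greater than $2R$ from $\p\Om$.

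Suppose that a reached set contains $B_R(x_0)$, where $B_{2R}(x_0)\subset\Om$. Finitely many applications of Case (II), at points of $\p B_R(x_0)$, give a larger reached set containing $B_{R+\rho'/2}(x_0)$. It contains $B_R(x_1)$ whenever $|x_1-x_0|\le\rho'/2$. Moving in this way along finitely many paths, we obtain a reached set containing $D$. All choices are independent of $M_1,M_2$ and $\ve$. The estimate for $\ve\le\ve_0$ is now the first inequality in \eqref{reached}. For $\ve>\ve_0$ it follows from the a priori bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{opt}]
Solutions of the vacuum system and of its transpose solve the Helmholtz equation. So there is a small ball $B\subset D$ on which any such solution $U$ differs from its Taylor polynomial of degree $l$ by at most $C2^{-l}\|U\|_\Om$. Place in $B$ a family of $n^3$ disjoint rescaled bump functions, of width comparable to $1/n$ and height $cn^{-4}$. Let $\mu=1$, and let $\gamma-1$ be the sum of any subfamily. For small $c$ this gives $2^{n^3}$ admissible media, at mutual distance $cn^{-4}$.

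For one of these media, let $Q$ be the difference between its matrix $A$ and that of the vacuum. Green's formula gives
\[
\la(\Lambda^{\p\Om}_M-\Lambda^{\p\Om}_I)f,g\ra=\la(Q+QGQ)U_f,V_g\ra,
\]
where $U_f$ and $V_g$ solve the vacuum system and its transpose, with $\nu\times U_f^1=f$ and $\nu\times V_g^2=g$. The right-hand side is a uniformly bounded form on $L^2(B)$. Polynomial fields of degree at most $l$ form a space of dimension $O(l^3)$, so the restrictions of these forms to it have a $2^{-l}$-net with at most $e^{Cl^7}$ elements. Take $n$ to be a large multiple of $l^{7/3}$. Then two of the media have boundary maps at distance at most $\ve=C2^{-l}$, while the media differ by at least $cl^{-28/3}$.
\end{proof}

\section{Proof of Theorem \ref{local}}\label{core}

In this section the constants $c,C,c_i,C_i,m$ depend only on $\Theta_0,\kappa,b$. The constant implicit in $O(\kappa)$ depends only on $\Theta_0$, whereas the one implicit in $\lesssim$ may also depend on $\Theta_1$. We always assume $r$ to be sufficiently small, and we write $\la\zeta\ra=1+|\zeta|$.

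\paragraph{Exponential solutions.}
Let $A$ be flat. For $\Phi=(X,\varphi)$, with $X$ a field and $\varphi$ a $\C^2$-valued function, set
\begin{align*}
\cD\Phi&=(\curl X-\nabla\varphi,\ \dv X),& \cV\Phi&=(AX-(\nabla A)A^{-1}\varphi,\ -A^{-1}\nabla A\cdot X),\\
\Pi\Phi&=X+\nabla(A^{-1}\varphi),& Js&=(s,\ -A^{-1}\dv s).
\end{align*}
The superscript $\sharp$ marks the corresponding objects for $A^t$. Direct computation gives $\cD^t=\cD$, $\cD^2=-\Delta$, $\cV^t=\cV^\sharp$, $J^t=\Pi^\sharp$, and
\begin{equation}\label{dirac}
(\cD-\cV)(U,0)=JPU,\qquad P\Pi\Phi=\text{first component of }(\cD-\cV)\Phi .
\end{equation}
We multiply $\cV$ by a cutoff supported in $B_{11}$ and equal to $1$ on $B_{10}$, keeping the same notation. Then $\cV=O(\kappa)$ in $W^{3,\infty}$, and \eqref{dirac} holds in $B_{10}$.

Let $\cD(\zeta)$ be the matrix defined by $\cD e^{\zeta\cdot x}=e^{\zeta\cdot x}\cD(\zeta)$ on constant vectors. We write $\zeta=\theta+i\xi$, and call $\zeta$ \emph{null} if $\zeta\cdot\zeta=0$. This means that $\xi$ lies on the circle $\Gamma_\theta=\{\xi\perp\theta,\ |\xi|=|\theta|\}$. If $\xi_\parallel\in\R$ and $\xi_\perp$ are the components of $\xi$ along $\theta$ and across it, then $\zeta\cdot\zeta=(|\theta|+i\xi_\parallel)^2-|\xi_\perp|^2$. Factoring the right-hand side, we obtain
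\begin{equation}\label{symbol}
|\zeta\cdot\zeta|\ge|\zeta|\dist(\xi,\Gamma_\theta).
\end{equation}
For $f$ supported in $\overline B_{11}$, put $\tilde f(\zeta)=\int e^{-\zeta\cdot x}f\,dx$ and define Faddeev's inverse of $\cD$ by
\[
\cG_\theta f(x)=-(2\pi)^{-3}\int_{\R^3}e^{\zeta\cdot x}\,\frac{\cD(\zeta)}{\zeta\cdot\zeta}\,\tilde f(\zeta)\,d\xi .
\]
It is a right inverse of $\cD$, it is a left inverse on compactly supported distributions, and $\cG_\theta^t=\cG_{-\theta}$. Let $\|f\|_{j,\zeta}=\|e^{-\zeta\cdot x}f\|_{H^j(B_{12})}$. For any $\zeta\in\C^3$ with real part $\theta$, and $|j|\le3$,
\begin{equation}\label{G}
\|\cG_\theta f\|_{j,\zeta}\le C\|f\|_{j,\zeta},\qquad \|\cG_\theta f\|_{j+1,\zeta}\le C\la\zeta\ra\|f\|_{j,\zeta},
\end{equation}
with an absolute constant $C$. Indeed, by \eqref{symbol} the multiplier is bounded by $C/\dist(\xi,\Gamma_\theta)$, whose integrals over unit cubes are uniformly bounded. Moreover, for functions supported in a fixed ball, the $\ell^2$ norm of the suprema of the Fourier transform over unit cubes is bounded by the $L^2$ norm, and likewise with Sobolev weights. Testing against such a function gives the first bound. For the second one uses also $|\xi-\im\zeta|\le2|\zeta|+\dist(\xi,\Gamma_\theta)$.

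For small $\kappa_0$ the operator $\cR_\theta=(I-\cG_\theta\cV)^{-1}\cG_\theta$ is defined by a Neumann series and obeys the bounds \eqref{G}. It inverts $\cD-\cV$ in the same sense. For null $\zeta\ne0$ the columns of
\[
\Phi(\zeta)=(I-\cG_\theta\cV)^{-1}\big[e^{\zeta\cdot x}\cD(\zeta)\big]
\]
solve $(\cD-\cV)\Phi=0$, and for every constant vector $\mathbf v$
\begin{equation}\label{cgo}
\|e^{-\zeta\cdot x}\Phi(\zeta)\mathbf v-\cD(\zeta)\mathbf v\|_{H^3(B_{12})}=O(\kappa)|\cD(\zeta)\mathbf v| .
\end{equation}

We need the dependence on $\theta\ne0$. We have $\p_{\theta_j}=2\p_{\bar\zeta_j}-i\p_{\xi_j}$ and $\p_{\bar\zeta_j}(\zeta\cdot\zeta)^{-1}=2\pi\bar\zeta_j\,\delta_0(\zeta\cdot\zeta)$, where $\delta_0$ is the Dirac mass in $\C$. Also $\delta_0(\zeta\cdot\zeta)\,d\xi=d\ell/(4|\theta|^2)$, with $d\ell$ the arc length on $\Gamma_\theta$. Hence the derivative in the direction $v$ is
\begin{equation}\label{dG}
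\p_v\cG_\theta f=\int_{\Gamma_\theta}c_v(\zeta)e^{\zeta\cdot x}\cD(\zeta)\tilde f(\zeta)\,d\ell,\qquad c_v(\zeta)=-\frac{v\cdot\bar\zeta}{8\pi^2|\theta|^2}.
\end{equation}
This holds first in the sense of distributions in $\theta$. Since $\cG_\theta f$ is continuous in $\theta$ for smooth $f$, and the right-hand side has a smooth kernel, continuous in $\theta$, it also holds in operator norm. Note that $\int|c_v|\,d\ell\le C|v|$. With $f_\theta=(I-\cV\cG_\theta)^{-1}f$ and $\Phi^0(\zeta)=(I-\cG_\theta\cV)^{-1}[e^{\zeta\cdot x}I]$, we deduce
\begin{equation}\label{dR}
\p_v\cR_\theta f=\int_{\Gamma_\theta}c_v(\zeta)\Phi(\zeta)\tilde f_\theta(\zeta)\,d\ell=\int_{\Gamma_\theta}c_v(\zeta)\Phi^0(\zeta)\la f,\Phi^\sharp(-\zeta)\ra\,d\ell .
\end{equation}
The second form follows by transposition, because $\cD(\zeta)^t=\cD(-\zeta)$.

\begin{proof}[Proof of Lemma \ref{push}]
If $P^tV=0$, then $\dv(A^tV)=0$. Therefore $V\in H^2_{loc}$ and $|\Delta V|\le C(|\nabla V|+|V|)$. Functions with these properties satisfy the three-ball inequality
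\[
\|V\|_{B_{2\varrho}(x)}\le C\|V\|_{B_\varrho(x)}^{\vartheta}\|V\|_{B_{3\varrho}(x)}^{1-\vartheta}
\]
for some $\vartheta\in(0,1)$, by the Carleman estimate for the Laplacian applied to each component, see \cite{H,LL}. On a small ball $A^t$ becomes flat after a dilation. By \eqref{dirac} and \eqref{G}, $V_0=\Pi^\sharp\cR_0^\sharp(s,0)$ solves there $P^tV_0=s$, with $\|V_0\|\le C\|s\|$. Subtracting $V_0$, we obtain the three-ball inequality for arbitrary smooth $V$, with $\|P^tV\|$ added to both factors.

Choose a connected open set $\cN'\Subset\cN$ containing $K\cup\overline B$. A finite chain of balls and Young's inequality give
\[
\|V\|_K\le Ce^{C\tau}\big(\|P^tV\|_{\cN'}+\|V\|_B\big)+e^{-\tau}\|V\|_{\cN'}
\]
for all smooth $V$. By the Hahn--Banach theorem, $\la s,V\ra=\la Y,P^tV\ra+\la f,V\ra+\la d,V\ra$, where $Y,d\in L^2(\cN')$ and $f\in L^2(B)$ have the stated $L^2$ bounds. The resulting equation $s=PY+f+d$ bounds $\curl Y$.
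\end{proof}

\paragraph{A bilinear form.}
From now on $\zeta,\zeta'$ are nonzero null vectors with real parts $\theta,\theta'$, and $N=|\theta|+|\theta'|$. The columns of
\[
U(\zeta)=\Pi_1\Phi_1(\zeta),\qquad V(\zeta')=\Pi_2^\sharp\Phi_2^\sharp(\zeta')
\]
solve $P_1U=0$ and $P_2^tV=0$ in $B_{10}$. By \eqref{cgo}, $\|U(\zeta)\|_{2,\zeta}\le C\la\theta\ra^2$, and similarly for $V(\zeta')$. Fix $\chi\in C_c^\infty(B_2)$ equal to $1$ near $\overline B_1$, and put
\[
\cB(U,V)=\la S(\chi U),\chi V\ra,\qquad t(\zeta,\zeta')=\cB(U(\zeta),V(\zeta')).
\]
Thus $t$ is a matrix. Decomposing space into cubes of side $r$, one sees that $\|e^{-\theta\cdot x}Te^{\theta\cdot x}\|\le Cr$ when $|\theta|\le1/r$. Since $x_3\le r$ on $K_r$, it follows that
\begin{equation}\label{triv}
|t(\zeta,\zeta')|\lesssim\la N\ra^4\qquad\text{if }\theta+\theta'=\sigma e_3,\ \sigma\ge0,\ N\le1/r .
\end{equation}
Under the same conditions, the contribution of $T$ to $t$ is $\lesssim r\la N\ra^4$. Condition (ii) improves \eqref{triv} when $\theta,\theta'$ are close to the positive $x_3$-axis.

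\begin{prop}\label{good}
There are $c_0,c_1\in(0,1)$ such that
\begin{equation}\label{good1}
|t(\zeta,\zeta')|\lesssim\la N\ra^4e^{-c_1\sigma}\qquad\text{if }\theta+\theta'=\sigma e_3,\ N\le(1+c_0)\sigma,\ N\le 1/r,
\end{equation}
and such that, for every solution of $P_1U=0$ in $B_2$,
\begin{equation}\label{good2}
|\cB(U,V(\zeta'))|\lesssim\la\theta'\ra^2e^{-c_1|\theta'|}\|U\|_{B_2}\qquad\text{if }\big|\theta'-|\theta'|e_3\big|\le c_0|\theta'|,\ |\theta'|\le1/r .
\end{equation}
\end{prop}

\begin{proof}
Let $P_1U=0$ and $P_2^tV=0$ in $B_2$. Apply Lemma \ref{push} to $s=1_{\{x_3\le-b/2\}}\nabla\chi\times U$, with $\cN=\cS$ and with $B$ contained in $\{x_3>0\}$. The field $U'=\chi U-Y$ has its source in $\cS$, and
\[
|P_1U'|_b\le Ce^{-\tau}|U|_0,\qquad |U'|_0+\|Y\|_{\curl}\le Ce^{C_1\tau}|U|_0 .
\]
Points of $K_r$ with $|x|\ge1-r$ satisfy $x_3\le-b/2$. Hence $|\la SY,\chi V\ra|\lesssim\|Y\|\,|V|_b$. Applying (ii) to $U'$ and $\chi V$, we get for every $\tau\ge0$
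\[
|\cB(U,V)|\lesssim e^{C_1\tau}|U|_0|V|_b+e^{-\tau}|U|_0|V|_0+e^{C_1\tau-1/r^2}\|U\|_{B_2}\|V\|_{B_2}.
\]
The same argument, applied to $V$, gives this inequality with the roles of $U$ and $V$ exchanged.

In \eqref{good1}, $\theta$ and $\theta'$ lie within $C\sqrt{c_0}\,\sigma$ of the segment $[0,\sigma e_3]$. One of them, say $\theta'$, has third component at least $\sigma/2$. Up to a factor $C\la N\ra^2e^{C\sqrt{c_0}\sigma}$, with $C$ independent of $c_0$, we then have
\[
|U(\zeta)|_0\le1,\qquad |V(\zeta')|_0\le1,\qquad |V(\zeta')|_b\le e^{-b\sigma/4}.
\]
Choose $\tau=b\sigma/(4C_1+4)$, and then $c_0$ small. The term containing $e^{-1/r^2}$ is negligible, because $N\le1/r$. This proves \eqref{good1}. The proof of \eqref{good2} is the same, with $\sigma=|\theta'|$.
\end{proof}

\paragraph{The maximum principle.}
We now extend \eqref{good1} to frequencies which are exponentially large compared with $\sigma$. Call $(\zeta,\zeta')$ a \emph{vertical pair} if $\theta+\theta'=\sigma e_3$ with $\sigma>0$, and $\im(\zeta+\zeta')$ is not a multiple of $e_3$. When one of the imaginary parts runs over its circle, the last condition excludes at most two points. These play no role in the integrals below.

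\begin{prop}\label{key}
There are $m\ge4$ and $c_2>0$ such that, for $2\le\tau\le r^{-c_2}$ and every vertical pair with $N\le\tau$,
\[
|t(\zeta,\zeta')|\lesssim\tau^me^{-c_1\sigma/2}.
\]
\end{prop}

\begin{proof}
\emph{Step 1. Coordinates.} After a rotation about $e_3$, the vector $k=\zeta+\zeta'$ has the form $(ia,0,k_3)$ with $a>0$. Choose $z=u+iv$, with $|v|<\pi/2$, and $z'=w+i\phi$ such that $k_3=a\cosh z$ and $\zeta_3-\zeta_3'=a\cosh z'$. The equations $\zeta\cdot\zeta=\zeta'\cdot\zeta'=0$ then give, for a suitable sign of $z'$,
\begin{equation}\label{param}
\zeta,\zeta'=\frac a2(i,0,\cosh z)\pm\frac a2(i\cosh z\cosh z',\ \sinh z\sinh z',\ \cosh z').
\end{equation}
Conversely, \eqref{param} defines null vectors for all $z,z'$. With $p_\pm=\cosh\frac{z\pm z'}2$ we have $\zeta=\frac a2(i(p_+^2+p_-^2),\,p_+^2-p_-^2,\,2p_+p_-)$, so that $|\theta|=\frac a2(|p_+|^2+|p_-|^2)$. The same holds for $|\theta'|$ with $\sinh$ in place of $\cosh$. Consequently
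\begin{equation}\label{coords}
\begin{gathered}
|\theta|,|\theta'|=\frac a2(\cosh u\cosh w\pm\cos v\cos\phi),\\
N=a\cosh u\cosh w,\qquad \sigma=a\cosh u\cos v,\qquad R:=\frac N\sigma=\frac{\cosh w}{\cos v}.
\end{gathered}
\end{equation}

\emph{Step 2. The $\bar\p$-equation.} Let $s\mapsto\zeta(s)$ be a holomorphic curve of null vectors, with derivative $\dot\zeta$. Then $\p_{\bar s}\theta=\overline{\dot\zeta}/2$. Differentiating the integral equation for $\Phi$ and using \eqref{dG}, we find
\[
\p_{\bar s}\Phi(\zeta)=-\frac1{16\pi^2|\theta|^2}\int\overline{\dot\zeta\cdot(\zeta+i\eta)}\ \Phi(\zeta+i\eta)\,n(\eta)\,d\ell(\eta),
\]
where $\eta$ runs over $\Gamma_\theta-\im\zeta$, and $n$ is the Fourier transform of $\cV e^{-\zeta\cdot x}\Phi(\zeta)$. By \eqref{cgo}, $|n(\eta)|\le C|\theta|\la\eta\ra^{-3}$. On this circle $2i\zeta\cdot\eta=|\eta|^2$, and $\dot\zeta\cdot\zeta=0$. Therefore
\[
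|\dot\zeta\cdot(\zeta+i\eta)|\le\min\big\{|\dot\zeta||\eta|,\ |\dot\zeta\mp\zeta||\eta|+|\eta|^2\big\}
\]
for either sign. We conclude that $\p_{\bar s}U(\zeta)$ is a superposition of solutions $U(\zeta+i\eta)$, \emph{all with the same real part $\theta$}, with total mass at most
\begin{equation}\label{mass}
\frac C{|\theta|}\min\big\{|\dot\zeta|,\ |\dot\zeta\mp\zeta|+\log(2+|\theta|)\big\}.
\end{equation}
The same is true for $V(\zeta')$.

\emph{Step 3. The weight.} Let $R_1=1+c_0/2$, define $C_2$ by $C_2(1-R_1^{-2})=5$, and set
\[
g(R)=-\int_1^Re^{2C_2/\sqrt y}\,\frac{dy}y,\qquad \Gamma(R)=1+\frac{C_2}{\sqrt R}.
\]
Then $R|g'|\ge1$, $Rg''=\Gamma|g'|$, and $\log R\le-g(R)\le e^{2C_2}\log R$. With a constant $\lambda\in(0,1)$ to be chosen, put
\[
L=2(e^{2C_2}+1)\log\tau,\qquad F=c_1\sigma\Big(1+\frac{g(R)-\lambda\log\sigma}L\Big).
\]
The weight $F$ depends only on $\theta$ and $\theta'$. Let $\cX$ be the set of vertical pairs with $N\le N_1:=2e^{L/\lambda}$. We choose $c_2$ so that $N_1\le1/r$. By \eqref{triv}, $\mathfrak m=\sup_\cX|t|e^F$ is finite. If $N\le\tau$ and $\sigma\ge1$, then $F\ge c_1\sigma/2$, while for $\sigma\le1$ the assertion follows from \eqref{triv}. It is thus enough to show that $\mathfrak m\lesssim e^{CL}$.

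Let $C_3$ be a large constant. By \eqref{triv} and \eqref{good1}, we have $|t|e^F\lesssim N_1^4e^{C_3L}$ at all pairs in $\cX$ at which $\sigma\le C_3L$, or $F\le0$, or $R\le1+c_0$. Consider any other pair in $\cX$, and mark its coordinates with the index $0$. Since $F>0$ there, $N_0\le e^{L/\lambda}$.

\emph{Step 4. A disc through the pair.} We construct a holomorphic disc $\{|s|\le\varrho\}$ of vertical pairs, centred at the given one, with $\varrho$ a small constant. On it $N$, $\sigma$ and $R$ will change by factors $1+O(\varrho)$. In particular the disc lies in $\cX$, $R\ge R_1$, and $|\theta|,|\theta'|\ge(N-\sigma)/2\ge cN$. We shall show that, for some $j\in[N_1^{-1/2},1]$ and some holomorphic $h$ with $h(0)=0$,
\begin{equation}\label{disc}
F(s)\ge F(0)+\re h(s)+cj\frac{\sigma_0}L|s|^2,\qquad |\p_{\bar s}t(s)|\le Cj\,\mathfrak m\,e^{-F(s)} .
\end{equation}
The constants $c,C$ here are independent of $\varrho$ and $C_3$.

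Suppose first that $\Gamma(R_0)\tan^2v_0\ge2$. Take $z=z_0+s\cos v_0$, keep $z'$ fixed, and let $j=1$. On the disc $\Gamma\tan^2v\ge3/2$ and $|\sin v|\ge c$. The function $f(v)=\cos v\;g(\cosh w/\cos v)$ satisfies
\[
f''+f=\cosh w\,|g'(R)|\,(\Gamma\tan^2v-1)\ge\frac c{\cos v}.
\]
Hence
\[
f(v)\ge f(v_0)\cos(v-v_0)+f'(v_0)\sin(v-v_0)+c\,\frac{(v-v_0)^2}{\cos v_0}.
\]
After multiplication by $a\cosh u$, the first two terms on the right become harmonic in $z$. So $\sigma g(R)=a\cosh u\,f(v)$ is at least a harmonic function, with the same value at $s=0$, plus $c\sigma_0(\im s)^2$. Observe that $2(\im s)^2=|s|^2-\re s^2$. Next, $\sigma$ is harmonic and $|\sigma-\sigma_0|\le C\sigma_0|s|$. Thus $\sigma\log\sigma$ is at most a harmonic function, with the same value at $s=0$, plus $C\sigma_0|s|^2$. Fixing $\lambda$ small, we obtain the first inequality in \eqref{disc}. The second follows from \eqref{mass}, because $|\dot\zeta|+|\dot\zeta'|\le CN$.

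Suppose now that $\Gamma(R_0)\tan^2v_0<2$. Take $z'=z_0'+s$, keep $z$ fixed, and let $j=R_0^{-1/2}$. Then $\sigma$ is constant and $\Gamma\tan^2v\le3$ on the disc. Since $\tanh^2w=1-(1+\tan^2v)R^{-2}$, we have
\[
\p_w^2\,g(R)=R|g'|\,(\Gamma\tanh^2w-1),\qquad
\Gamma\tanh^2w-1\ge\frac{C_2(1-R^{-2})}{\sqrt R}-\frac4{R^2}\ge\frac1{\sqrt R}.
\]
Taylor's formula in $w$ and the identity $2(\re s)^2=|s|^2+\re s^2$ give the first inequality in \eqref{disc}. By \eqref{param}, choosing the sign according to that of $w_0$,
\[
|\dot\zeta\mp\zeta|+|\dot\zeta'\mp\zeta'|\le Ca\cosh u=\frac{CN}{\cosh w}\le\frac{CN}R ,
\]
because $\cos^2v\geq1/3$. As $N\ge R$, the mass \eqref{mass} is at most $CR^{-1/2}$. This is the second inequality.

\emph{Step 5. Conclusion.} Fix $\varrho$ with $2C\varrho\le1/4$, and then $C_3$ with $cC_3\varrho^2\ge1$, where $c,C$ are the constants in \eqref{disc}. The function $t(s)e^{F(0)+h(s)}$ is bounded by $\mathfrak me^{-j}$ on the circle $|s|=\varrho$, and its $\bar s$-derivative is bounded by $Cj\mathfrak m$ in the disc. By the Cauchy--Pompeiu formula,
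\[
|t(0)|e^{F(0)}\le(e^{-j}+j/4)\,\mathfrak m\le(1-j/4)\,\mathfrak m\le\big(1-\tfrac14N_1^{-1/2}\big)\mathfrak m .
\]
The supremum $\mathfrak m$ is therefore the supremum over the pairs already treated in Step 3, and $\mathfrak m\lesssim N_1^4e^{C_3L}$.
\end{proof}

\paragraph{Proof of (a).}
Let $\tau=r^{-c_3}$, with $c_3=\min\{c_2,1/5\}$, and let $\sigma=m'\log\tau$, with $m'=2(m+1)/c_1$. For $k=\sigma e_3+i\xi$ put
\[
\hat q(k)=\int\chi^2e^{k\cdot x}q\,dx,\qquad \mathfrak q=\max_{\xi\in\R^3}|\hat q(k)| .
\]
A function in $H^2(B_2)$ has an extension with integrable Fourier transform. Hence, with an absolute constant,
\begin{equation}\label{mult}
\Big|\int\chi^2e^{k\cdot x}qf\,dx\Big|\le C\,\mathfrak q\,\|f\|_{H^2(B_2)}.
\end{equation}
In particular $|\nabla_\xi\hat q|\le C\mathfrak q$. Starting from a maximum point and moving by a small absolute distance, we find $\xi$, not a multiple of $e_3$, with $|\hat q(k)|\ge\mathfrak q/2$ and $|\xi_3|\ge c$. By \eqref{symbol}, $|k\cdot k|\ge c|k|$, with $c$ absolute. If $|k|\ge\tau$, the $BV$ bound gives $\mathfrak q\lesssim\sigma/\tau$.

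Suppose that $|k|\le\tau$. Taking $z'=i\pi/2$ in \eqref{param}, we write $k=\zeta+\zeta'$ with $|\theta|=|\theta'|$ and $\sigma\le N\le|k|$. For a unit vector $a\in\C^2$, let $\varphi_0=A_1(0)a$ and $\mathbf v=(|\zeta|^{-2}\bar\zeta\varphi_0,0)$. Then $\cD(\zeta)\mathbf v=(O(\kappa),\varphi_0)$. By \eqref{cgo} and flatness, the field $U=U(\zeta)\mathbf v$ has the form
\[
U^l=e^{\zeta\cdot x}\big((a_l+O(\kappa))\zeta+O(\kappa)\big),\qquad l=1,2,
\]
where the first error is scalar and both errors are measured in $H^2(B_2)$. We construct $V$ in the same way from $\zeta'$ and a unit vector $a'$. Since $2\zeta\cdot\zeta'=k\cdot k$ and $H^2(B_2)$ is an algebra, \eqref{mult} yields
\[
|k\cdot k|\,|a'\cdot\hat q(k)a|\le O(\kappa)\big(|k\cdot k|+|k|\big)\mathfrak q+2|\la q\chi U,\chi V\ra| .
\]
Choose $a,a'$ to realize the norm of $\hat q(k)$. If $\kappa_0$ is small, the first term on the right is absorbed. Proposition \ref{key}, together with the bound for the contribution of $T$ stated after \eqref{triv}, gives
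\[
\mathfrak q\lesssim\tau^me^{-c_1\sigma/2}+r\tau^4\lesssim1/\tau .
\]

In both cases $\mathfrak q\lesssim\tau^{-1/2}$. The function $q_\sigma=\chi^2e^{\sigma x_3}q$ is bounded and has variation $\lesssim\sigma$. Mollifying it at a scale $l$, we get
\[
\|q_\sigma\|\lesssim\mathfrak q\,l^{-3/2}+(l\sigma)^{1/2}.
\]
With $l=\tau^{-1/4}$ this is $\lesssim\tau^{-1/10}$. Let $\rho_1=\min\{1/(20m'),b/2\}$. Since $\chi=1$ on $K_0\cap\{x_3\ge-\rho_1\}$, we conclude that
\begin{equation}\label{qsmall}
\|q\|_{\{x_3\ge-\rho_1\}}\lesssim r^{c_3/20}.
\end{equation}
We set $\rho=\min\{\rho_1/2,\,c_1/4,\,b/8,\,1/11\}$. Then (a) holds for any $c_*<c_3/20$.

\paragraph{Proof of (b).}
For $s$ compactly supported in $B_2$, let $\cH_\theta s$ be the first component of $\cR_\theta Js$, built with $A_2$. By \eqref{dirac}, $\cH_\theta P_2Z=Z$ for $Z$ compactly supported in $B_2$. By \eqref{G} and the second formula in \eqref{dR},
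\begin{gather}
\|\cH_\theta s\|_{0,\theta}\le C\la\theta\ra^2\|s\|_{0,\theta},\qquad \|\cH_\theta s\|_{0,\theta}\le Ce^{3|\theta|}\|s\|_*,\label{H1}\\
\|\p_v\cH_{-\theta'}s\|_{0,-\theta'}\le C|v|\operatorname*{ess\,sup}_{\im\zeta'\in\Gamma_{\theta'}}|\la s,V(\zeta')\ra| .\label{H2}
\end{gather}
Let now $\tau=r^{-c_4}$ and $\sigma_1=C_4\tau$, where $C_4$ is large and $c_4\in(0,c_3/20)$ is small. Define
\[
\cT U=\cH_{-\sigma_1e_3}\big(\chi S(\chi U)\big).
\]

\emph{Step 1. $\cT U$ approximates $Z$.} Let $U,Z,d$ be as in (b), and let $\mathfrak n=\|U\|+\|Z\|+e^{1/r^2}\|d\|_*$. Then
\[
P_2(\chi Z)=\chi S(\chi U)+\big[\chi S((1-\chi)U)+\nabla\chi\times Z\big]+\chi d .
\]
The bracket is supported in $\{x_3\le-b/2\}$. Applying $\cH_{-\sigma_1e_3}$ and using \eqref{H1}, we obtain, for $C_4\ge8/b$,
\begin{equation}\label{approx}
\|Z-\cT U\|_{B_\rho}\lesssim e^{-\tau}\mathfrak n .
\end{equation}

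\emph{Step 2. $\cT$ is bounded on solutions.} Let $P_1U=0$ in $B_2$ and $s=\chi S(\chi U)$, so that $\la s,V\ra=\cB(U,V)$. Integrate \eqref{H2} along $\theta'=\sigma e_3$, $1\le\sigma\le\sigma_1$. By \eqref{H1} and \eqref{good2},
\begin{equation}\label{bounded}
\|\cT U\|_{B_\rho}\lesssim\Big(1+\int_1^{\sigma_1}\sigma^2e^{(\rho-c_1)\sigma}d\sigma\Big)\|U\|_{B_2}\lesssim\|U\|_{B_2}.
\end{equation}

\emph{Step 3. $\cT$ is small on exponential solutions.} We claim that, if $|\theta|\le\tau$ and $\theta$ is not on the $x_3$-axis, then
\begin{equation}\label{Tcgo}
\|e^{-\theta\cdot x}\cT U(\zeta)\|_{B_\rho}\lesssim\tau^{-5}.
\end{equation}
Let $s=\chi S(\chi U(\zeta))$ and $\sigma_0=m''\log\tau$. We move $\theta'$ along the line $\sigma e_3-\theta$, $\sigma_0\le\sigma\le\sigma_1$, and then along the segment from $\sigma_1e_3-\theta$ to $\sigma_1e_3$.

At the initial point we use \eqref{H1}, \eqref{qsmall} and the embedding $H^2\subset L^\infty$, which give
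\[
\|e^{-\theta\cdot x}\cH_{\theta-\sigma_0e_3}s\|_{B_\rho}\lesssim e^{\rho\sigma_0}\tau^4\big(r^{c_3/20}+e^{-\rho_1\sigma_0}\big).
\]
By \eqref{H2} and Proposition \ref{key}, the first part of the path contributes to the left-hand side of \eqref{Tcgo} at most a constant times
\[
\tau^m\int_{\sigma_0}^{\sigma_1}e^{(\rho-c_1/2)\sigma}d\sigma\lesssim\tau^me^{-c_1\sigma_0/4}.
\]
On the second part \eqref{good2} applies if $C_4$ is large. Since $\|U(\zeta)\|_{B_2}\le C\tau^2e^{2\tau}$, this part contributes $\lesssim e^{-\tau}$, again for large $C_4$. Choosing $m''$ large, and then $c_4$ small, we obtain \eqref{Tcgo}.

\emph{Step 4. Expansion of a solution near a point.} Let $\theta_1,\dots,\theta_4$ be the vertices of a regular tetrahedron centred at $0$, with $|\theta_j|=\tau$, none of whose edges meets the $x_3$-axis. For $y\in B_\rho$ put
\[
w_y(x)=\sum_je^{\theta_j\cdot(x-y)}\ge e^{\tau|x-y|/3},\qquad \chi_j=\frac{e^{\theta_j\cdot(x-y)}}{w_y}.
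\]
Then $\sum_j\chi_j=1$ and $\nabla\chi_j=\sum_i\chi_i\chi_j(\theta_j-\theta_i)$. Take $\tilde\chi\in C_c^\infty(B_{10})$ equal to $1$ on $B_9$. For \emph{any} field $U\in L^2(B_{12})$ define, with $\cR_\theta$ now built with $A_1$,
\[
\cE_yU=\Pi_1\sum_{i<j}(\cR_{\theta_j}-\cR_{\theta_i})f_{ij},\qquad f_{ij}=\tilde\chi\chi_i\chi_j\cD(\theta_j-\theta_i)(U,0).
\]
For $\theta$ on the edge $[\theta_i,\theta_j]$ we have $e^{-\theta\cdot(x-y)}\chi_i\chi_j\le1/w_y$. Integrating the first formula in \eqref{dR} along the edges, we see that $\cE_yU=\int U(\zeta)\,d\mu(\zeta)$. Here $\mu$ is a vector measure, carried by null vectors whose real parts lie on the edges, and
\[
\int e^{\theta\cdot y}\,d|\mu|\le C\tau^2\|U/w_y\|.
\]
Hence \eqref{Tcgo} gives
\begin{equation}\label{TE}
\|\cT\cE_yU\|_{B_\rho\cap B_{1/\tau}(y)}\lesssim\tau^{-3}\|e^{-\tau|x-y|/3}U\| .
\end{equation}

Suppose now that $P_1U=0$ in $B_{12}$. Each function $\tilde\chi\chi_j(U,0)$ has compact support, so it equals
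\[
\cR_{\theta_j}\big[\big(\tilde\chi\,\cD(\nabla\chi_j)+\chi_j\cD(\nabla\tilde\chi)\big)(U,0)\big].
\]
Summing over $j$ and applying $\Pi_1$, we obtain in $B_9$
\[
U-\cE_yU=\Pi_1\sum_j\cR_{\theta_j}\big[\chi_j\cD(\nabla\tilde\chi)(U,0)\big].
\]
The left-hand side solves the first system. By \eqref{G}, its norm in $L^2(B_2)$ is at most
\[
C\tau e^{(2+\rho)\tau-(9-\rho)\tau/3}\|U\|\le Ce^{-\tau/2}\|U\|.
\]
Combining this with \eqref{approx} and \eqref{bounded}, we get
\begin{equation}\label{ZE}
\|Z-\cT\cE_yU\|_{B_\rho}\lesssim e^{-\tau/2}\mathfrak n .
\end{equation}

\emph{Step 5. The operator $T'$.} Partition $B_\rho$ into at most $C\tau^3$ measurable sets $E_i\subset B_{1/\tau}(y_i)$, with $y_i\in B_\rho$. Let $B^i$ be the ball with centre $y_i$ and radius $\tau^{-1/4}$, and define
\[
T'U=\sum_i1_{E_i}\,\cT\cE_{y_i}(1_{B^i}U).
\]
This operator has width at most $2\tau^{-1/4}$, and $\|T'\|\lesssim\tau^{-3/2}$ by \eqref{TE}. By \eqref{ZE}, and by \eqref{TE} applied to $(1-1_{B^i})U$,
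\[
\|Z-T'U\|_{B_\rho}\lesssim\tau^{3/2}\big(e^{-\tau/2}+e^{-\tau^{3/4}/3}\big)\mathfrak n .
\]
For small $r$ these three bounds give (b) with $r'=\tau^{-1/5}$, that is, with $c_*=c_4/5$. Neither $\rho$ nor $c_*$ depends on $\Theta_1$. This completes the proof of Theorem \ref{local}. \qed

\end{document}
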